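# Koszul algebras with irrational Hilbert series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove, over every field, the conjecture of Polishchuk and Positselski that a Koszul algebra has a rational Hilbert series. Up to adding a rational function, the generating series of any sequence computable in linear space is the Hilbert series of a Koszul algebra. In positive characteristic we determine all Hilbert series of Koszul algebras modulo rational functions: they are the same as those of arbitrary finitely presented graded algebras. We also obtain Koszul algebras with transcendental growth rate, and Koszul operads whose generating series are not differentially algebraic.

## 1. Introduction

Let $k$ be a field. A *graded algebra* is an associative algebra $A=k\oplus A_1\oplus A_2\oplus\cdots$ with finite-dimensional components. Its Hilbert series is $H_A(t)=\sum_n(\dim A_n)t^n$. It is *Koszul* if the module $k$ has a graded free resolution whose $i$-th term is generated in degree $i$. A Koszul algebra has finitely many generators, of degree 1, and finitely many relations, of degree 2.

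MacMahon's Master Theorem says that an infinite "bosonic" series is the inverse of a determinant. Garoufalidis, Lê and Zeilberger [GLZ] proved a quantum version, $\mathrm{Ferm}\cdot\mathrm{Bos}=1$, and Foata and Han [FH] studied it under various quadratic commutation rules. Hai and Lorenz [HL] showed that every Koszul algebra $A$ has such a Master Theorem. At the identity matrix it becomes
$$H_{A^!}(-t)\,H_A(t)=1,$$
where $A^!$ is the quadratic dual. In the classical and quantum cases the first factor is a polynomial, so the second is rational. In general both factors are infinite series. The basic question is whether rationality survives.

**Conjecture** (Polishchuk–Positselski [PP, Ch. 7, §1]). *The Hilbert series of every Koszul algebra is a rational function.*

### Previous results

The conjecture holds for commutative algebras and for algebras of finite global dimension. It was also known for:

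- algebras with a quadratic Gröbner basis, by Govorov's theorem [Go];
- algebras defined by Hecke symmetries [Da];
- algebras with a Koszul filtration [Pi];
- Koszul algebras of linear growth [PP].

Polishchuk and Positselski proved that Koszul algebras with a given number of generators have only finitely many Hilbert series. Finitely presented algebras with irrational Hilbert series go back to Shearer [Sh] and Anick [An], but to my knowledge no Koszul example was known; the problem is listed as open in [LP]. Iyudu and Shkarin [IS] disproved a different conjecture of [PP], on global dimension.

### New results

For power series $f,g$, write $f\equiv g$ if $f-g\in\mathbb Q(t)$.

**Theorem A.** *Over every field there is a Koszul algebra $A$ with*
$$H_A(t)\equiv\sum_{j\ge0}t^{2^j}.$$

This series has the unit circle as a natural boundary. By Moore's theorem on $\sum t^{2^j}$ [Mo], it satisfies no algebraic differential equation.

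Theorem A is a special case of the next result. A sequence of nonnegative integers $(a_n)$ is *computable in linear space* if a deterministic Turing machine, given $n$, writes $a_n$ in binary using $O(n)$ cells, output included. Examples are $\binom{2n}{n}$, the partition numbers, and the indicator functions of the primes and of the powers of 2.

**Theorem B.** *Let $k$ be any field and let $(a_n)$ be computable in linear space. Then there is a Koszul $k$-algebra $A$ with $H_A\equiv\sum a_nt^n$.*

In positive characteristic we obtain a complete description. A *linear-space machine* is a nondeterministic Turing machine that uses $O(n)$ cells on inputs of length $n$ and all of whose computations halt. Let $\mathrm{acc}(w)$ be its number of accepting computations on input $w$. The class $\mathrm{Mod}_p\mathrm{SPACE}(n)$ consists of the languages $\{w: p\nmid\mathrm{acc}(w)\}$. The *census series* of a language $L$ is $\sum_{w\in L}t^{|w|}$.

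**Theorem C.** *Let $k$ be any field of characteristic $p>0$, and let $f\in\mathbb Z[[t]]$. The following are equivalent.*

1. *$f\equiv H_A$ for some Koszul $k$-algebra $A$.*
2. *$f\equiv H_C$ for some finitely presented graded $k$-algebra $C$.*
3. *$f\equiv\sum_{w\in L}t^{|w|}$ for some $L\in\mathrm{Mod}_p\mathrm{SPACE}(n)$.*

Thus, in positive characteristic and modulo rational functions, Koszulity imposes no condition on the Hilbert series beyond finite presentation. I do not know whether (2) implies (1) in characteristic zero.

**Corollary D.** *Over every field there exist:*

1. *a Koszul algebra $A$ whose growth rate $\lim(\dim A_n)^{1/n}$ is transcendental;*
2. *Koszul operads, both nonsymmetric and symmetric, generated by finitely many binary operations, whose generating series are not differentially algebraic.*

Part 2 disproves the conjecture stated in [La, Conjecture 3.1]; compare [KP].

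### Method

Section 2 constructs Koszul algebras from tensor powers of a bimodule over a finite-dimensional algebra. Section 3 shows that such tensor powers can record the rank of an idempotent along a nonlinear recursion for modules over a finitely presented algebra. Section 4 applies this to repeated squaring of a matrix, which already disproves the conjecture. Sections 5–7 prove the statements above.

The three-vertex algebra in Section 3 is suggested by the realization of finitely presented algebras as universal localizations, due to Neeman, Ranicki and Schofield [NRS]. The recently announced counterexample to the little finitistic dimension conjecture [O] also concerns unbounded homological behaviour over one finite-dimensional algebra. I have not compared the methods, and no result of that paper is used here.

## 2. Koszul algebras from tensor powers

Let $\Lambda$ be a finite-dimensional $k$-algebra and $P$ a finite-dimensional $\Lambda$-bimodule. Write $P^n$ for the $n$-th tensor power of $P$ over $\Lambda$, with $P^0=\Lambda$.

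**Proposition 2.1.** *Suppose that $\operatorname{Tor}^\Lambda_i(P,P^n)=0$ for all $i,n\ge1$. Then the subalgebra*
$$A=k\oplus P\oplus P^2\oplus\cdots$$
*of the tensor algebra $T_\Lambda(P)$ is Koszul.*

*Proof.* Call a finite-dimensional left $\Lambda$-module $Z$ *good* if
$$\operatorname{Tor}_i^\Lambda(P,P^n\otimes_\Lambda Z)=0\qquad(i\ge1,\ n\ge0).$$
Free modules of finite rank are good. If $Z$ is good, so is $P\otimes_\Lambda Z$.

Let $Z$ be good, and let $Z'$ be the kernel of the action map $\Lambda\otimes_kZ\to Z$. The sequences
$$0\to P^n\otimes_\Lambda Z'\to P^n\otimes_kZ\to P^n\otimes_\Lambda Z\to0\tag{1}$$
are exact by induction on $n$, because $\operatorname{Tor}_1^\Lambda(P,P^n\otimes_\Lambda Z)=0$. Their long exact Tor sequences show that $Z'$ is good.

Consider the graded $A$-module $M(Z)=\bigoplus_{n\ge0}P^n\otimes_\Lambda Z$. The action map $A\otimes_kZ\to M(Z)$ is bijective in degree 0, and in degree $n\ge1$ it is the surjection in (1). We therefore have an exact sequence of graded $A$-modules
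$$0\to M(P\otimes_\Lambda Z')(-1)\to A\otimes_kZ\to M(Z)\to0,$$
where $(-1)$ raises degrees by one. Since $P\otimes_\Lambda Z'$ is good, we can iterate. This gives a free resolution of $M(Z)$ whose $i$-th term is generated in degree $i$.

The augmentation ideal of $A$ is $M(P)(-1)$, and $P$ is good. Hence $A$ is Koszul. ∎

If $P$ is projective as a left module and as a right module, tensoring with $P$ on either side is exact. It then acts linearly on the Grothendieck group of finite-dimensional modules, which has finite rank. So for finite-dimensional left and right modules $X$ and $Y$,
$$\sum_n\dim(P^n\otimes_\Lambda X)\,t^n\equiv0,\qquad \sum_n\dim(Y\otimes_\Lambda P^n)\,t^n\equiv0.\tag{2}$$
This argument does not apply when $X$ and $Y$ are both present, and that is the source of our examples.

**Corollary 2.2.** *Let $P$ be projective on each side. Let $X$ and $Y$ be finite-dimensional left and right modules with $\operatorname{Tor}_i^\Lambda(Y,P^n\otimes_\Lambda X)=0$ for all $i\ge1$ and $n\ge0$. Then there is a Koszul algebra $A$ with*
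$$H_A\equiv\sum_{n\ge0}\dim(Y\otimes_\Lambda P^n\otimes_\Lambda X)\,t^{n+2}.$$

*Proof.* Put $\Lambda_*=k\times\Lambda\times k$ and $P_*=Y\oplus P\oplus X$. The first factor $k$ acts on the left of $Y$, and the last acts on the right of $X$. For $n\ge2$,
$$P_*^n=P^n\oplus(Y\otimes_\Lambda P^{n-1})\oplus(P^{n-1}\otimes_\Lambda X)\oplus(Y\otimes_\Lambda P^{n-2}\otimes_\Lambda X).$$
For $i,n\ge1$,
$$\operatorname{Tor}_i^{\Lambda_*}(P_*,P_*^n)=\operatorname{Tor}^\Lambda_i\bigl(Y\oplus P,\ P^n\oplus(P^{n-1}\otimes_\Lambda X)\bigr).$$
This vanishes by the hypothesis, since $P$ is right projective and $P^n$ is left projective. Apply Proposition 2.1 to $P_*$. By (2), the first three summands of $P_*^n$ contribute rational series. ∎

## 3. Realizing nonlinear recursions

Let $R$ be a finitely presented $k$-algebra, with no grading assumed. Let $\rho:R\to\mathrm{Mat}_d(R)$ be a unital homomorphism. For a left $R$-module $N$, let $FN$ be the space $N^d$ with $R$ acting through $\rho$.

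A *rank sequence* is a sequence of the form
$$r_n=\dim(e\,F^nN),$$
where $R$ and $\rho$ are as above, $e\in R$ is an idempotent, and $N$ is finite-dimensional. The functor $F^h$ is defined by an iterate of $\rho$. So if $(r_n)$ is a rank sequence, then so is $(r_{hn+l})_n$ for $h\ge1$ and $l\ge0$.

**Theorem 3.1.** *For every rank sequence $(r_n)$ there is a Koszul algebra $A$ with $H_A\equiv\sum r_nt^n$.*

The proof occupies this section.

### 3.1. Passing to a finite-dimensional algebra

Fix a finite presentation of $R$. Let $V\subset R$ be the span of the words of length at most $\ell$ in the generators. Choose $\ell\ge1$ so that it bounds the degrees of the relations and $e\in V$. Let $I$ be the kernel of the multiplication map $V\otimes V\to R$.

Then $R$ is presented by the space $V$, subject to the relation that $1\in V$ is the unit and the relations $\sum v_iw_i=0$ for $\sum v_i\otimes w_i\in I$. Indeed, these relations identify each word of length at most $\ell$ with the product of its letters, so they imply the original relations.

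Define the finite-dimensional algebra
$$B=\begin{pmatrix}k&0&0\\ V&k&0\\ (V\otimes V)/I&V&k\end{pmatrix},$$
with diagonal idempotents $\varepsilon_0,\varepsilon_1,\varepsilon_2$. For $v\in V$, let $v'\in\varepsilon_1B\varepsilon_0$ and $v''\in\varepsilon_2B\varepsilon_1$ be its two copies.

A left $B$-module consists of spaces $U_0,U_1,U_2$ and maps $v':U_0\to U_1$, $v'':U_1\to U_2$, linear in $v$, such that $\sum v_i''w_i'=0$ whenever $\sum v_i\otimes w_i\in I$. An $R$-module $N$ gives a $B$-module $\widetilde N$: take $U_0=U_1=U_2=N$, and let $v'$ and $v''$ act as $v$.

**Lemma 3.2.** *There is a bounded complex $\Phi$ of finite-dimensional projective $B$-bimodules such that, for every $R$-module $N$, the homology of $\Phi\otimes_B\widetilde N$ is the $B$-module $\widetilde{FN}$ in degree 0 and vanishes in other degrees.*

*Proof.* Let $\mathcal K$ be the homotopy category of bounded complexes of finitely generated projective right $B$-modules. The complexes $K$ for which $K\otimes_B\widetilde N$ is acyclic for every $N$ form a thick subcategory $\mathcal A$. Let $\mathcal T=\mathcal K/\mathcal A$ be the Verdier quotient. Call a chain map an *equivalence* if its cone lies in $\mathcal A$.

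We use the standard properties of this quotient [Ne, Ch. 2]. The category $\mathcal T$ is triangulated and $\mathcal K\to\mathcal T$ is exact. Every morphism of $\mathcal T$ has the form $s^{-1}g$, with $g$ a chain map and $s$ an equivalence. Each functor $H_*(-\otimes_B\widetilde N)$ factors through $\mathcal T$.

*An action of $R$ in $\mathcal T$.* Put $E_i=\varepsilon_iB$. Left multiplication gives maps $v':E_0\to E_1$ and $v'':E_1\to E_2$. The maps $1'$ and $1''$ are equivalences. Define
$$\theta(v)=(1')^{-1}v'\in\operatorname{End}_{\mathcal T}(E_0).$$
Since $1''v'=v''1'$, we have
$$\theta(v)\theta(w)=(1''1')^{-1}v''w'.$$
Also $\theta(1)=\mathrm{id}$. Hence $\theta$ extends to a homomorphism $R\to\operatorname{End}_{\mathcal T}(E_0)$. It induces the given action of $R$ on $E_0\otimes_B\widetilde N=N$.

Put $K_0=E_0^d$. Applying $\theta$ to the entries of $\rho$ gives a homomorphism $\eta:R\to\operatorname{End}_{\mathcal T}(K_0)$. It makes $K_0\otimes_B\widetilde N$ into the module $FN$.

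*Lifting the arrows $v'$.* Write the morphism $V\otimes K_0\to K_0$ with components $\eta(v)$ as $s_1^{-1}g_1$, where
$$g_1:V\otimes K_0\to K_1,\qquad s_1:K_0\to K_1.$$
Add to $K_1$ the contractible cone of the identity of $V\otimes K_0$, and add to $g_1$ the inclusion into that cone. We may thus assume that $g_1$ is split injective in every degree.

*Lifting the arrows $v''$.* The composite
$$\iota:I\otimes K_0\hookrightarrow V\otimes V\otimes K_0\xrightarrow{1\otimes g_1}V\otimes K_1$$
is split injective in every degree. So its cokernel $Q$ lies in $\mathcal K$ and completes $\iota$ to an exact triangle.

Consider the morphism $V\otimes K_1\to K_0$ in $\mathcal T$ with components $\eta(v)s_1^{-1}$. Its composite with $\iota$ is zero, since $\sum\eta(v_i)\eta(w_i)=0$ for $\sum v_i\otimes w_i\in I$. It therefore factors through $Q$ in $\mathcal T$. Write the resulting morphism $Q\to K_0$ as $s_2^{-1}g$, with $g:Q\to K_2$ and $s_2:K_0\to K_2$. Let $g_2$ be the composite chain map $V\otimes K_1\to Q\to K_2$. Then $g_2\iota=0$ as an equality of chain maps.

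*The bimodule complex.* The maps $v'=g_1(v\otimes-)$ and $v''=g_2(v\otimes-)$ thus satisfy the relations of $B$. They make $K=K_0\oplus K_1\oplus K_2$ a complex of $B$-bimodules. In $\mathcal T$ we have
$$s_1^{-1}v'=\eta(v)=s_2^{-1}v''s_1.$$
So $s_1$ and $s_2$ identify the homology of $K\otimes_B\widetilde N$ with $\widetilde{FN}$, in degree 0.

Finally, $B\otimes B^{\mathrm{op}}$ has finite global dimension, because its quiver has no oriented cycles. Choose a bounded resolution $\Phi\to K$ by finite-dimensional projective bimodules. As a map of complexes of right $B$-modules, it is a homotopy equivalence. It therefore remains a quasi-isomorphism after tensoring with $\widetilde N$. ∎

Now fix a finite-dimensional $R$-module $N$, and put
$$X_n=\Phi^{\otimes_Bn}\otimes_B\widetilde N.$$
The functor $\Phi\otimes_B-$ preserves quasi-isomorphisms. By induction, the homology of $X_n$ is $\widetilde{F^nN}$, concentrated in degree 0.

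### 3.2. Regarding complexes as modules

Let $D$ be the four-dimensional algebra generated by orthogonal idempotents $\pi_0,\pi_1$ with sum 1 and an element $\partial$, subject to
$$\partial^2=0,\qquad\partial\pi_i=\pi_{1-i}\partial.$$
Put $\Lambda=B\otimes D$. A left $\Lambda$-module is a $\mathbb Z/2$-graded complex of left $B$-modules. We regard bounded complexes as $\Lambda$-modules by reducing degrees modulo 2.

The tensor product of complexes $\Phi\otimes_B-$ is an exact $k$-linear functor on $\Lambda$-modules, and it preserves direct sums. It is therefore isomorphic to $P\otimes_\Lambda-$, where $P=\Phi\otimes_B\Lambda$. The finite-dimensional bimodule $P$ is right projective because the functor is exact.

It is also left projective. Indeed, filtering $\Phi$ by homological degree gives a finite filtration of the left module $P$. Its quotients are the projective modules $\Phi_i\otimes_kD$, up to a shift of parity.

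As $\Lambda$-modules, we have
$$X_n=P^n\otimes_\Lambda\widetilde N.\tag{3}$$

### 3.3. Reading off the rank

Put $f=1-e\in V$, and define two elements of $B$:
$$u_0=e'+e''+1''1',\qquad u_1=f'+f''+1''1'.$$
Then $u_0u_1=e''f'=0$ and $u_1u_0=f''e'=0$. For a finite-dimensional $R$-module $M$, they act on $\widetilde M=M^3$ by
$$u_0=\begin{pmatrix}0&0&0\\ e&0&0\\ 1&e&0\end{pmatrix},\qquad u_1=\begin{pmatrix}0&0&0\\ f&0&0\\ 1&f&0\end{pmatrix}.$$
Decomposing $M=eM\oplus fM$ gives
$$\operatorname{rk}u_0=\dim M+\dim eM,\qquad\operatorname{rk}u_1=2\dim M-\dim eM.\tag{4}$$

In $\Lambda$, put
$$\alpha=\partial+u_0\pi_0-u_1\pi_1,\qquad\beta=\partial+u_1\pi_0-u_0\pi_1.$$
Then
$$\alpha\beta=(u_1\partial\pi_0-u_0\partial\pi_1)+(u_0\partial\pi_1-u_1\partial\pi_0)=0,$$
and likewise $\beta\alpha=0$.

Call a finite-dimensional left $\Lambda$-module $Z$ *exact* if $\ker\alpha=\operatorname{im}\beta$ and $\ker\beta=\operatorname{im}\alpha$ on $Z$. For such $Z$, put
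$$\delta(Z)=\operatorname{rk}(\alpha|_Z)-\operatorname{rk}(\beta|_Z).$$
We need three facts.

**(a)** *If two terms of a short exact sequence are exact, then so is the third, and $\delta$ is additive.* The first claim follows from the long exact homology sequence of the periodic complexes defined by $\alpha$ and $\beta$. In a short exact sequence of acyclic complexes, the cycles also form short exact sequences. So both ranks are additive.

**(b)** *If $Z$ is acyclic for $\partial$, then $Z$ is exact and $\delta(Z)=0$.* Use the filtration by submodules
$$0\subset\varepsilon_2Z\subset(\varepsilon_1+\varepsilon_2)Z\subset Z.$$
Its quotients are the acyclic complexes $\varepsilon_iZ$. On each quotient $u_0=u_1=0$, so $\alpha=\beta=\partial$. Now apply (a).

**(c)** *The module $X_n$ is exact, and $\delta(X_n)=2r_n-d^n\dim N$.* Let $X'\subset X_n$ be the subcomplex consisting of the terms of positive homological degree and the cycles of degree 0. The quotient $X_n/X'$ is acyclic. So is the kernel of the surjection $X'\to H_0(X_n)=\widetilde{F^nN}$. By (a) and (b), it suffices to treat $\widetilde{F^nN}$. On this module $\alpha=u_0$ and $\beta=u_1$. By (4), their ranks add up to the dimension of the module, which gives exactness. Their difference is as stated.

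*Proof of Theorem 3.1.* By (b), the left module $\Lambda$ is exact. Hence the right module $Y=\Lambda/\beta\Lambda$ has the free resolution
$$\cdots\xrightarrow{\beta}\Lambda\xrightarrow{\alpha}\Lambda\xrightarrow{\beta}\Lambda\to Y\to0,$$
whose maps are left multiplications. By (c), $\operatorname{Tor}^\Lambda_i(Y,X_n)=0$ for $i\ge1$, and
$$\dim(Y\otimes_\Lambda X_n)=\frac{\dim X_n+\delta(X_n)}2=r_n+\frac{\dim X_n-d^n\dim N}{2}.$$
The last fraction has a rational generating series, by (2) and (3). Corollary 2.2 now gives a Koszul algebra with $H_A\equiv\sum r_nt^{n+2}$. Starting from $F^2N$ instead of $N$ gives $H_A\equiv\sum r_nt^n$. ∎

## 4. Repeated squaring

Let $\Omega$ be a finite alphabet. An *automatic matrix* over $\Omega$ is a sequence $T=(T_n)_{n\ge0}$ of matrices over $k$, with the rows and columns of $T_n$ indexed by $\Omega^n$, whose entries are computed by one deterministic finite automaton. The automaton reads two words $y,x$ of equal length in parallel, from left to right. The entry $T_n(y,x)$ is a scalar attached to the state it reaches.

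The matrix $T_n$ acts on the space $k[\Omega^n]$ by $x\mapsto\sum_yT_n(y,x)\,y$.

**Proposition 4.1.** *Let $T$ be an automatic matrix, and let $L_{\rm in},L_{\rm out}$ be regular languages over $\Omega$. Assume one of the following:*

- **(D)** *each $T_n$ sends every word to a word or to zero;*
- **(P)** *$k=\mathbb F_p$.*

*Define*
$$c(n,j)=\#\Bigl\{x\in L_{\rm in}\cap\Omega^n:\sum_{y\in L_{\rm out}\cap\Omega^n}T_n^{2^j}(y,x)\ne0\Bigr\}.$$
*Then $r_m=\sum_{n+j=m-1}c(n,j)$ is a rank sequence.*

*Proof.* Put $q=2$ in case (D) and $q=p$ in case (P). We first build a finitely presented algebra in which the result of the test is an idempotent and squaring is an endomorphism.

**Step 1: the algebra $S$.** Its generators are $\sigma$ and $\tau_i,\gamma_i,\omega_i,\Delta_i$ for $1\le i\le q$. For a word $w$ in the letters $\tau,\gamma,\omega$, let $w_i$ be the same word with subscript $i$ on every letter, and put $\widehat w=w_1\cdots w_q$. For letters $f,g\in\{\tau,\gamma,\omega\}$, impose the relations
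$$f_ig_l=g_lf_i\quad(i\ne l),\qquad\omega_i^2=\omega_i,\tag{5}$$
$$\sigma\widehat f\sigma=\sigma\widehat f,\qquad\sigma\widehat f\Delta_i=\Delta_if_i,\tag{6}$$
$$\sigma\widehat\omega=\widehat\omega=\Delta_i\widehat\omega.\tag{7}$$

By (5), the map $w\mapsto\widehat w$ is multiplicative. If (6) holds for two words $f$ and $g$, it holds for $fg$:
$$\sigma\widehat f\widehat g\sigma=\sigma\widehat f\sigma\widehat g\sigma=\sigma\widehat f\sigma\widehat g=\sigma\widehat f\widehat g,$$
$$\sigma\widehat f\widehat g\Delta_i=\sigma\widehat f\sigma\widehat g\Delta_i=\sigma\widehat f\Delta_ig_i=\Delta_if_ig_i.$$
So (6) holds for all nonempty words. In particular, $S$ has an endomorphism $\psi$ that sends each $\tau_i$ to $\tau_i^2$ and fixes the other generators.

Now take $w=\omega\gamma\tau\omega$. By (5), the idempotent $\widehat\omega$ commutes with each $w_i$, and $\widehat\omega\widehat w=\widehat w=\widehat w\widehat\omega$. Using (7), then (6), then (7), we get
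$$w_i\widehat\omega=\Delta_i\widehat\omega w_i=\Delta_iw_i\widehat\omega=\sigma\widehat w\Delta_i\widehat\omega=\sigma\widehat\omega\widehat w=\widehat w.$$
Multiplying these identities for $i=1,\dots,q$ gives $\widehat w=\widehat w^{\,q}$. Hence $e=\widehat w^{\,q-1}$ is an idempotent of $S$.

**Step 2: the modules $W_n$.** For $x\in\Omega^n$, define three operators on $k[\Omega^n]$:

- $\tau=T_n$;
- $\gamma y=y$ if $x\in L_{\rm in}$ and $y\in L_{\rm out}$, and $\gamma y=0$ otherwise;
- $\omega y=x$ for every word $y$.

On $k[\Omega^n]^{\otimes q}$, let $f_i$ act as $f$ on the $i$-th factor. Let $\sigma$ sort a tuple of words $(y_1,\dots,y_q)$ into lexicographic order. Let $\Delta_i$ send it to $(y_i,\dots,y_i)$.

Relations (5) and (7) are clear. The operator $\sigma$ is the projection onto the $q$-th symmetric power followed by a section. Since $f^{\otimes q}$ descends to the symmetric power, the first relation in (6) holds. The second says that, in the symmetric algebra of $k[\Omega^n]$,
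$$\Bigl(\sum_zf(z,y)\,z\Bigr)^q=\sum_zf(z,y)\,z^q.$$
In case (D) this holds because $fy$ is a word or zero. In case (P) it is the Frobenius identity.

We have defined an $S$-module for each $x\in\Omega^n$. Let $W_n$ be their direct sum. For a given $x$, we have $\omega\gamma\tau^{2^j}\omega=\mu_x\omega$. Here $\mu_x$ is the sum in the definition of $c(n,j)$ if $x\in L_{\rm in}$, and $\mu_x=0$ otherwise. So $\psi^j(e)$ acts on the summand indexed by $x$ as $\mu_x^{q(q-1)}\widehat\omega$. Since $\widehat\omega$ has rank one on that summand,
$$\dim\bigl(\psi^j(e)W_n\bigr)=c(n,j).\tag{8}$$

**Step 3: producing $W_{n+1}$ from $W_n$.** The basis vectors $(x;y_1,\dots,y_q)$ of $W_n$ are the words of length $n$ over $\Theta=\Omega^{q+1}$. Every generator of $S$ acts by an automatic matrix over $\Theta$. Indeed, finite automata can test equality, lexicographic order and membership in regular languages, and finitely many automata can run in parallel.

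For an automatic matrix $M$ over $\Theta$ and letters $a,b\in\Theta$, define the block $M^{ab}$ by
$$M^{ab}_n(y,x)=M_{n+1}(ay,bx).$$
It is computed by the same automaton, started in a possibly different state. So the matrices of the generators of $S$ lie in a finite set $\mathcal G$ of automatic matrices that is closed under taking blocks.

Let $\mathcal R\subset k\langle\mathcal G\rangle$ be the space of noncommutative polynomials of degree at most $q+2$ that act as zero on every $W_n$. This space is finite-dimensional, so
$$R_1=k\langle\mathcal G\rangle/(\mathcal R)$$
is finitely presented.

The substitution $M\mapsto(M^{ab})_{a,b}$ sends a polynomial $g\in\mathcal R$ to a matrix of polynomials of degree at most $q+2$. These act on $W_n$ as the blocks of the zero operator $g|_{W_{n+1}}$, so they lie in $\mathcal R$. We obtain a homomorphism
$$\lambda:R_1\to\mathrm{Mat}_{|\Theta|}(R_1),$$
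and the functor it defines sends $W_n$ to $W_{n+1}$.

Relations (5)–(7) have degree at most $q+2$. So there is also a homomorphism $\varphi:S\to R_1$ compatible with the actions on all $W_n$.

**Step 4: combining the two recursions.** Put $R=R_1\times S\times k$ and $d=|\Theta|+1$. A finite product of finitely presented algebras is finitely presented. Define
$$\rho(a,b,z)=\Bigl(\operatorname{diag}(\lambda(a),\varphi(b)),\ \operatorname{diag}(\psi(b),z,\dots,z),\ z\cdot1_d\Bigr),$$
an element of $\mathrm{Mat}_d(R_1)\times\mathrm{Mat}_d(S)\times\mathrm{Mat}_d(k)=\mathrm{Mat}_d(R)$. The factor $k$ serves only to make the matrix sizes agree.

An $R$-module $N$ is a triple $(N_1,N_2,N_3)$ of modules over the three factors. The $R_1$-component of $FN$ is $N_1^{|\Theta|}$, with action through $\lambda$. Its $S$-component is $\varphi^*N_1\oplus\psi^*N_2$, where the stars denote restriction of scalars.

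Start from $N=(W_0,0,0)$. By induction, $F^mN$ has $R_1$-component $W_m$ and $S$-component
$$\bigoplus_{n+j=m-1}(\psi^j)^*W_n.$$
By (8), the idempotent $(0,e,0)$ has rank $r_m$ on $F^mN$. ∎

**A first counterexample.** Take $\Omega=\{0,1\}$. Let $T$ send $0^a10^{b+1}$ to $0^{a+1}10^b$, and all other words to zero. Take $L_{\rm in}=10^*$ and $L_{\rm out}=0^*1$. Then $c(n,j)=1$ if $n=2^j+1$, and $c(n,j)=0$ otherwise. By Theorem 3.1, over every field there is a Koszul algebra with
$$H_A\equiv\sum_{j\ge0}t^{2^j+j+2}.$$
The right side is not a polynomial and has arbitrarily long gaps, so it is not rational.

## 5. Linear-space computations

**Proposition 5.1.** *Let $L\subset\Sigma^*$. Suppose that $L$ is decided by a deterministic linear-space machine, or that $\operatorname{char}k=p$ and $L\in\mathrm{Mod}_p\mathrm{SPACE}(n)$. Then there is a Koszul $k$-algebra $A$ with $H_A\equiv\sum_{w\in L}t^{|w|}$.*

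*Proof.* Extension of scalars preserves Koszulity and Hilbert series. So in the second case we may assume $k=\mathbb F_p$.

The usual tape reduction and compression add only deterministic steps, so they preserve the number of accepting computations. We may therefore assume that the machine has one tape and stays within the $n\ge1$ input cells, whose ends are marked. A configuration is then a word in $\Gamma^n$, for a fixed alphabet $\Gamma$, with one letter carrying the head and the state. The initial configurations form a regular language, and so do the accepting ones.

All computations halt, so none repeats a configuration. Each therefore has fewer than $|\Gamma|^n$ steps. Declare each accepting configuration to be its own unique successor. Give no successor to rejecting configurations or to words that are not configurations. The matrix of the successor relation is automatic, since a step changes only the letters next to the head. For every $m\ge|\Gamma|^n$, the number of paths of length $m$ from the initial configuration of $w$ to an accepting configuration is $\mathrm{acc}(w)$.

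Next we add a clock. Choose $h$ with $2^{h-1}\ge|\Gamma|$, and put
$$\Omega=\Gamma\times\{0,\dots,2^h-1\}.$$
Read the second track of a word as an integer in base $2^h$. Let $T$ perform one machine step on the first track and add 1 on the second, giving the zero vector on overflow. Then $T$ is automatic. It satisfies (D) if the machine is deterministic.

Let $L_{\rm in}$ consist of the initial configurations with clock 0. Let $L_{\rm out}$ consist of the accepting configurations with clock $2^{hn-1}$, where $n$ is the length. This clock value has leading digit $2^{h-1}$ and all other digits zero, so both languages are regular.

The clock forces $c(n,j)=0$ unless $j=hn-1$. Since $2^{hn-1}\ge|\Gamma|^n$, we have $c(n,hn-1)=|L\cap\Sigma^n|$. The rank sequence of Proposition 4.1 therefore satisfies
$$r_{(h+1)n}=|L\cap\Sigma^n|\qquad(n\ge1).$$
Apply Theorem 3.1 to the rank sequence $(r_{(h+1)n})_n$. ∎

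**Proof of Theorems A and B.** The number $a_n$ has $O(n)$ binary digits. Choose $b\ge2$ with $a_n\le b^n$ for all $n\ge1$. Let
$$L=\{w\in\{0,\dots,b-1\}^*:\operatorname{val}(w)<a_{|w|}\},\tag{9}$$
where $\operatorname{val}(w)$ is the value of $w$ in base $b$. This language is decided in deterministic linear space, and it has $a_n$ words of each length $n\ge1$. Proposition 5.1 gives Theorem B. Theorem A is the case where $a_n$ is the indicator of the powers of 2. ∎

## 6. Proof of Theorem C

Koszul algebras are finitely presented, so (1) implies (2). Proposition 5.1 shows that (3) implies (1).

For the remaining implication we need the linear-space version of the known fact that matrix rank over $\mathbb F_p$ can be found by counting modulo $p$ [BDHM]. We include a proof, since we need polynomial entries.

Let $\mathcal F$ be the class of $\mathbb F_p$-valued functions of the form $\mathrm{acc}\bmod p$ for a linear-space machine. Besides an input word of length $n$, we allow as arguments a fixed number of indices with $O(n)$ bits.

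Consider a family of matrices of size $2^{O(n)}$, indexed by such arguments. Suppose that their entries are polynomials over $\mathbb F_p$ of degree $2^{O(n)}$ in a fixed number of variables. Call the family *explicit* if the coefficient of a given monomial in a given entry is a function in $\mathcal F$.

**Lemma 6.1.** *If $M$ is explicit, the indicator of the condition $\operatorname{rk}M\le r$ belongs to $\mathcal F$. Here rank is taken over the field of rational functions.*

*Proof.* The class $\mathcal F$ contains the functions computable in deterministic linear space. It is closed under sums over an index with $2^{O(n)}$ values: guess the index and run the machine. It is closed under products over such an index: run the machine for each value in turn, reusing space, and accept if every run accepts.

A product of $2^{O(n)}$ matrices from an explicit family is explicit. For scalar matrices, guess a path of indices one step at a time and run the machine for each entry along it, storing only the current step. For polynomial matrices, truncate at a sufficiently high degree $2^{O(n)}$ in each variable. Then replace each entry by its multiplication matrix in the monomial basis, which reduces to the scalar case.

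We use Mulmuley's theorem [Mu]. For a matrix $M$ over any field and new variables $y,z$, put
$$Z=\operatorname{diag}(1,y,\dots,y^{m-1})\begin{pmatrix}0&M\\ M^{\mathsf T}&0\end{pmatrix},$$
where $m$ is the size of the block matrix. The theorem says that $\det(1-zZ)$ has degree exactly $2\operatorname{rk}M$ in $z$.

Let $Z_i$ be the upper left $i\times i$ submatrix of $Z$. Cramer's rule gives the telescoping product used by Chistov [Ch]:
$$G:=\frac1{\det(1-zZ)}=\prod_{i=1}^m\ \sum_{l\ge0}z^l\,(Z_i^l)_{ii}.$$
So the truncation of $G$ modulo $z^{m+1}$ is explicit. The polynomial $\det(1-zZ)$ is the truncation of $\sum_{l=0}^m(1-G)^l$ modulo $z^{m+1}$, so it is explicit too.

The required indicator is $\prod(1-c^{p-1})$, where $c$ runs over the coefficients in $\det(1-zZ)$ of the monomials of $z$-degree greater than $2r$, within the degree bounds. ∎

Now let $C$ be a finitely presented graded algebra. Choose finitely many homogeneous generators of positive degree and finitely many homogeneous relations. Let $m_n$ be the number of words of degree $n$ in the generators. Let $M_n$ be the matrix whose rows are the coefficient vectors of the products $ugv$ of degree $n$, where $u,v$ are words and $g$ is a defining relation. Then
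$$\dim C_n=m_n-\operatorname{rk}M_n.$$
After padding with zero rows and columns, $M_n$ is indexed by strings of $O(n)$ bits. Its entries lie in a fixed finite subset of $k$. Both $m_n$ and any given entry can be computed in deterministic space $O(n)$.

The entries generate a field that is a finite extension, of degree $\kappa$ say, of a rational function field $\mathbb F_p(y_1,\dots,y_s)$ with $s\ge0$. Replace each entry by its $\kappa\times\kappa$ multiplication matrix, and clear denominators by one fixed polynomial. This gives an explicit matrix of rank $\kappa\operatorname{rk}M_n$.

Define $L$ by (9), with $a_n=\dim C_n$ and $b$ sufficiently large. A word $w$ of length $n$ lies in $L$ exactly when
$$\kappa\operatorname{rk}M_n\le\kappa\,(m_n-\operatorname{val}(w)-1).$$
By Lemma 6.1, $L\in\mathrm{Mod}_p\mathrm{SPACE}(n)$. Its census series is $H_C$. So (2) implies (3). ∎

## 7. Proof of Corollary D

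Let $A$ be the algebra of Theorem A. Write $H_A(t)=r(t)+\sum_jt^{2^j}$, with $r\in\mathbb Q(t)$.

**Growth.** The sequence $\dim A_n$ is positive and submultiplicative. So $g=\lim(\dim A_n)^{1/n}$ exists, $g\ge1$, and $\dim A_n\ge g^n$ for all $n$. Thus $tH_A(t)$ increases from $0$ to $\infty$ on $[0,1/g)$. Let $t_0$ be the point where it equals 1.

Free products of Koszul algebras are Koszul [PP, Ch. 3, §1]. The free product $A*k[x]$ has Hilbert series $H_A/(1-tH_A)$, so its growth rate is $1/t_0$.

The series $r$ converges for $|t|<1/g$, so it has no pole at $t_0$. If $t_0$ were algebraic, then
$$\sum_jt_0^{2^j}=1/t_0-r(t_0)$$
would be algebraic. This contradicts Mahler's theorem [Ma] that $\sum_j\xi^{2^j}$ is transcendental for every algebraic $\xi$ with $0<|\xi|<1$.

**Operads.** We use a standard construction of an operad from a graded algebra (compare [QXZZ]). Define a nonsymmetric operad by $\mathcal P(n)=A_{n-1}$, with identity $1\in A_0$. Put $a\circ_1b=ab$, and put $a\circ_ib=0$ when $i>1$ and $b$ has positive degree. This operad is generated by $\mathcal P(2)$, and its generating series is $tH_A(t)$.

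The bar complex of $\mathcal P$ is spanned by planar rooted trees whose vertices of arity $m\ge2$ are labelled by $A_{m-1}$. The differential contracts internal edges, and only edges at a first input contribute. Replace each vertex by the binary left comb of the same arity. The resulting binary tree is unchanged by the differential, so the complex splits into summands indexed by binary trees.

Suppose that the maximal chains of left edges in a binary tree have $n_1,\dots,n_l$ vertices. Its summand is the tensor product of the parts of internal degrees $n_1,\dots,n_l$ of the bar complex of $A$. Since $A$ is Koszul, the homology of this summand lies in homological degree $n_1+\dots+n_l$, which is the arity minus one. Hence $\mathcal P$ is Koszul.

The symmetric operad with components $\mathcal P(n)\otimes k[\mathfrak S_n]$ has the same bar complex tensored with $k[\mathfrak S_n]$, so it is also Koszul. Its exponential generating series is $tH_A(t)$. By Moore's theorem, this series is not differentially algebraic. ∎
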